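\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,tikz-cd}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sq}{\subseteq}
\newcommand{\Lotimes}{\otimes^{\mathbf{L}}}
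\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\length}{length}

\begin{document}

\title{The first Frobenius pushforward generates \\ the bounded derived category}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\vspace{-30pt}

\begin{abstract}
We prove that for every $F$-finite ring $R$ the module $F_*R$ generates the bounded derived category of finitely generated $R$-modules. This answers a question of Ballard, Iyengar, Lank, Mukhopadhyay and Pollitz. As applications, we obtain a derived form of Frobenius descent with no hypothesis on the Frobenius summands of $R$, and we show that the first iterate of Frobenius detects finite projective dimension over every Noetherian local ring of prime characteristic.
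\end{abstract}

\section{Introduction}

Let $R$ be a commutative Noetherian ring of characteristic $p>0$, and let $e \geq 1$ be an integer. Kunz's theorem says that the single module $F^e_*R$ decides whether $R$ is regular \cite{Kunz}, and the choice of $e$ plays no role in it. For finer homological statements one has usually needed $e$ to be large. We are concerned with two instances of this.

\begin{enumerate}[(1)]
\item If $R$ is $F$-finite, for which $e$ does $F^e_*R$ generate the bounded derived category $D^b(R)$?
\item If $R$ is local, for which $e$ does the vanishing of $\Tor^R_i(N,F^e_*R)$ for $i \gg 0$ force a finitely generated module $N$ to have finite projective dimension?
\end{enumerate}

Question (2) is the older one. Peskine and Szpiro proved that these Tor modules vanish for all $i>0$ when $N$ has finite projective dimension \cite{PS}, and Herzog proved a converse which assumes the vanishing for infinitely many $e$ \cite{Herzog}. Koh and Lee showed that one value of $e$ is enough if it is large in terms of $R$ \cite{KL}; see also \cite{AIM} \cite{DIM}. For complete intersections every $e \geq 1$ works \cite{AM} \cite{Dutta}. A survey is given in \cite{Miller}.

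Question (1) is a strengthening of (2). It was studied by Ballard, Iyengar, Lank, Mukhopadhyay and Pollitz \cite{BILMP}, whose paper is the closest to this one. They show that $F^e_*R$ generates $D^b(R)$ in the following cases:
\begin{enumerate}[(a)]
\item The integer $p^e$ exceeds the codepth of $R$, that is, the largest difference between the embedding dimension and the depth of a localization of $R$.
\item The ring $R$ is locally a complete intersection, and $e=1$.
\item The ring $R$ is a Veronese subring of $k[x,y]$, and $e=1$.
\end{enumerate}
In their introduction they ask whether $F_*R$ is always a generator. To our knowledge, both (1) and (2) have remained open for $e=1$.

In this paper we show that every $e \geq 1$ works in both questions, for all rings. There is an analogy with Quinlan-Gallego's Frobenius descent for rings of finite $F$-representation type \cite{QG}. He replaces the Frobenius pullback, which behaves badly on a singular ring, by a well behaved functor over an auxiliary ring. He then compares different iterates of Frobenius by Morita theory, which comes down to factoring an identity map through a Frobenius pushforward at each prime. We work in the derived category. Our auxiliary ring is the Koszul complex, the substitute for the pullback is a cyclic tensor power, and the map to be factored is the identity of the residue field.

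Section \ref{scn-background} fixes notation, and Section \ref{scn-cyclic} explains how the Frobenius pullback of a complex is recovered from its $p$-th tensor power. In Section \ref{scn-Koszul} we prove the local statement from which everything else follows.

\begin{theorem*}[{Thm.~\ref{thm-local}}]
Let $(R,\fm,k)$ be a Noetherian local ring of characteristic $p>0$, and let $K$ be the Koszul complex on a generating set of $\fm$. For every complex $M$ of $R$-modules and every $e \geq 1$, the complex $F^e_*(K \otimes_R M)$ is isomorphic in $D(R)$ to its homology.
\end{theorem*}

This was known for large $e$ \cite[Thm.~6.2.2]{AIM} \cite[Thm.~2.1]{BILMP}. The proof rests on a degree count. After tensoring a minimal complex with $K$ and changing the basis, the part of the differential that lowers degrees by $m$ has coefficients of degree at least $m/2$ in $K$. In a $p$-th tensor power this becomes $pm/2 \geq m$, whereas the obstructions to the theorem lie in $H_{m-1}(K)$.

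In Section \ref{scn-descent} we globalize, and answer (1).

\begin{theorem*}[{Thm.~\ref{thm-generation}, \ref{thm-descent}}]
Let $R$ be an $F$-finite ring.
\begin{enumerate}[\upshape (i)]
\item If $M \in D^b(R)$ has full support then $F^e_*M$ generates $D^b(R)$ for every $e \geq 1$. In particular, $F_*R$ generates $D^b(R)$.
\item The differential graded algebras $\RHom_R(F^e_*R,F^e_*R)$, for $e \geq 1$, are all derived Morita equivalent.
\end{enumerate}
\end{theorem*}

There is also a version of (i) for schemes (Corollary \ref{cor-schemes}). In Section \ref{scn-applications} we answer (2), without assuming $F$-finiteness.

\begin{theorem*}[{Cor.~\ref{cor-pd}}]
Let $R$ be a Noetherian local ring of characteristic $p>0$ and embedding dimension $\nu$, and let $N$ be a finitely generated $R$-module. If $\Tor^R_i(N,F_*R)=0$ for $\nu+1$ consecutive values of $i>0$, then $N$ has finite projective dimension.
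\end{theorem*}

\begin{remark}
The relation between the Frobenius twist and the Tate cohomology of a $p$-th tensor power is not new, and it does not come from \cite{QG}. It goes back to the construction of Steenrod operations \cite{SE}, and it is central to the work of Kaledin \cite{Kaledin} and of Nikolaus and Scholze \cite{NS}. Section \ref{scn-cyclic} is an account of what we need from this circle of ideas. The strategy of splitting the residue field off a Koszul complex is that of \cite{AIM} \cite{AHIY} \cite{BILMP}. Our contribution is the estimate in Section \ref{scn-Koszul}.
\end{remark}

\begin{remark}
The range $e \geq 1$ is optimal, since $R$ itself generates $D^b(R)$ only when $R$ is regular. We do not claim that the number $\nu+1$ above is optimal. Fewer vanishing Tor modules are needed for large $e$ \cite{KL} and for complete intersections \cite{AM}, although one is not enough in general \cite{DLM}.
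\end{remark}

\section{Background} \label{scn-background}

\subsection{The Frobenius endomorphism}

Throughout, $R$ is a commutative ring of prime characteristic $p$. We write $F^e_*$ for restriction of scalars along the map $r \mapsto r^{p^e}$; this functor is exact and commutes with localization. We call $R$ $F$-finite if it is Noetherian and $F_*R$ is finitely generated.

We write $F^*$ for extension of scalars along Frobenius. If $v$ is an element of a module $V$, then $F^*v$ denotes its image in $F^*V$, so that $F^*(rv)=r^pF^*v$. Applying $F^*$ to a complex of free modules raises the entries of its matrices to the $p$-th power. If $Q$ is a bounded complex of finite free modules with dual $Q^\vee$, and $X$ is any complex, there are isomorphisms of complexes of abelian groups
\begin{equation} \label{eqn-adjunction}
X \otimes_R F^*(Q^\vee) \cong \Hom_R(F^*Q,X) \cong \Hom_R(Q,F_*X).
\end{equation}

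\subsection{Complexes}

Complexes are graded homologically and we use the Koszul sign rule. Unlabelled tensor products are over $R$. For a complex $X$ and an integer $t$, the subcomplex $\tau_{\geq t}X$ agrees with $X$ in degrees above $t$, consists of the cycles in degree $t$, and is zero below. The homology of $X/\tau_{\geq t}X$ agrees with that of $X$ in degrees below $t$, and vanishes in the other degrees.

Let $K$ be the Koszul complex on elements $x_1,\dots,x_\nu \in R$, and let $J=(x_1,\dots,x_\nu)$. Then $K$ is a graded-commutative differential graded (dg) algebra with $K_0=R$ and $\partial K_1=J$. Since a product of cycles is a cycle, we have
\begin{equation} \label{eqn-multiplicative}
(\tau_{\geq s}K)\cdot(\tau_{\geq t}K) \sq \tau_{\geq s+t}K \qquad (s,t \geq 0).
\end{equation}
The functor $K \otimes (-)$ is exact and preserves quasi-isomorphisms, and $J$ annihilates the homology of $K \otimes M$ for every complex $M$.

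\begin{lemma} \label{lemma-filtered}
Let $f \colon X \to X'$ be a filtered map of complexes with finite filtrations. If each $\gr_i f$ is surjective on $H_0$ and injective on $H_{-1}$, then so is $f$.
\end{lemma}
\begin{proof}
A chain map has these two properties exactly when $H_0$ of its cone vanishes. The cone of $f$ has a finite filtration whose quotients are the cones of the maps $\gr_i f$.
\end{proof}

\subsection{Thick subcategories}

We let $D(R)$ be the derived category of $R$. When $R$ is Noetherian, $D^b(R)$ is the subcategory of complexes whose total homology is finitely generated. For an object $G$ of a triangulated category, $\thick(G)$ is the smallest full triangulated subcategory that contains $G$ and is closed under direct summands. We say that $G$ generates the category if $\thick(G)$ is all of it.

\section{Frobenius pullback and cyclic powers} \label{scn-cyclic}

\subsection{The Tate construction}

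Let $C=\langle \sigma \rangle$ be a cyclic group of order $p$, so that $\F_p[C]=\F_p[\sigma]/(\sigma-1)^p$. Let $W$ be the acyclic complex which in each degree $n \in \Z$ is the free $\F_p[C]$-module on one generator $w_n$, with
\[
\partial w_n=\begin{cases} (\sigma-1)\,w_{n-1} & \text{if $n$ is odd,} \\ (\sigma-1)^{p-1}w_{n-1} & \text{if $n$ is even.} \end{cases}
\]

\begin{definition}
For a bounded complex $N$ of $R[C]$-modules we set $\T(N):=W \otimes_{\F_p[C]} N$. This is a complex of $R$-modules.
\end{definition}

\begin{lemma} \label{lemma-Tate}
The functor $\T$ has the following properties.
\begin{enumerate}[\upshape (i)]
\item It preserves short exact sequences, and it sends bounded acyclic complexes to acyclic complexes.
\item If $L$ is a bounded complex of $R$-modules with trivial action, then $\T(L \otimes N) \cong L \otimes \T(N)$ naturally.
\item The complex $\T(R[C])$ is contractible. If $R$ has the trivial action, then $\T(R)$ has one copy of $R$ in each degree and zero differential.
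\end{enumerate}
\end{lemma}
\begin{proof}
For (i), note that each $W_n$ is free, and that the double complex $W \otimes_{\F_p[C]} N$ has finite diagonals because $N$ is bounded. The isomorphism in (ii) interchanges $W$ and $L$. For (iii), we have $\T(R[C])=W \otimes_{\F_p} R$, and $W$ is contractible over $\F_p$. The last assertion holds because $\sigma-1$ kills a trivial module.
\end{proof}

\subsection{The cyclic power of a complex}

\begin{setup} \label{setup-cyclic}
Let $(P,d)$ be a bounded complex of finite free $R$-modules. Fix a homogeneous basis $\{u_a\}$ of $P$, and write $|a|$ for the degree of $u_a$. The group $C$ acts on the complex $P^{\otimes p}$ by permuting the factors cyclically. We let $P^{\otimes p}_s$ be the degree $s$ term of $P^{\otimes p}$, viewed as a complex concentrated in degree $s$. We let $\Fil_i P^{\otimes p}$ be the subcomplex formed by the terms of degree less than $p(i+1)$, and we set
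\[
T:=\T(P^{\otimes p}), \qquad \Fil_iT:=\T(\Fil_iP^{\otimes p}), \qquad Y_i:=\T(P^{\otimes p}_{pi}).
\]
Thus $\gr_iT$ involves the terms $P^{\otimes p}_s$ with $\lfloor s/p \rfloor=i$, and it contains $Y_i$ as a subcomplex.
\end{setup}

\begin{lemma} \label{lemma-graded-pieces}
With notation as in Setup \ref{setup-cyclic}:
\begin{enumerate}[\upshape (i)]
\item If $p \nmid s$ then $\T(P^{\otimes p}_s)$ is contractible. Hence $Y_i \to \gr_iT$ is a quasi-isomorphism.
\item We have $Y_i=Y_i^\circ \oplus Y_i'$, where $Y_i^\circ$ is a complex of free modules with zero differential and $Y_i'$ is contractible.
\item There is an $R$-linear isomorphism $\iota_i \colon F^*P_i \to H_i(\gr_iT)$ that sends $F^*v$ to the class of $w_{i-pi} \otimes v^{\otimes p}$ for every $v \in P_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
The group $C$ permutes the basis elements $u_{a_1} \otimes \cdots \otimes u_{a_p}$ up to sign. The orbit of a nonconstant tuple has $p$ elements, and it spans a free $R[C]$-module. An element $u_a^{\otimes p}$ has degree $p|a|$, and it is fixed by $\sigma$ because $(-1)^{|a|(p-1)}=1$ in $\F_p$. Now (i) and (ii) follow from Lemma \ref{lemma-Tate}, where $Y_i^\circ$ is spanned by the elements $w_n \otimes u_a^{\otimes p}$ with $|a|=i$, and $Y_i'$ comes from the nonconstant tuples.

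For (iii), define $\iota_i$ by the given formula on the basis elements $F^*u_a$. It is an isomorphism by (i) and (ii). If $v=\sum_a r_au_a$ then $v^{\otimes p}=\sum_a r_a^pu_a^{\otimes p}+v'$, where $v'$ is an invariant element in the span of the nonconstant tuples. Then $w_{i-pi} \otimes v'$ is a cycle of $Y_i'$, and so it is a boundary. Therefore the formula holds for $v$.
\end{proof}

\begin{lemma} \label{lemma-connecting}
Let $\delta_i \colon H_i(\gr_iT) \to H_{i-1}(\gr_{i-1}T)$ be the connecting homomorphism. There is a constant $c_i \in \F_p^\times$ such that $\delta_i \circ \iota_i=c_i \, \iota_{i-1} \circ F^*d$.
\end{lemma}
\begin{proof}
Consider first the ring $\F_p$ and the complex $E=(\F_p \xrightarrow{1} \F_p)$, placed in degrees $i$ and $i-1$. The complex $\T(E^{\otimes p})$ is acyclic by Lemma \ref{lemma-Tate}(i), and its only nonzero graded pieces are $\gr_i$ and $\gr_{i-1}$. Its connecting homomorphism is therefore an isomorphism of one-dimensional spaces. Under $\iota_i$ and $\iota_{i-1}$ it is multiplication by some $c_i \in \F_p^\times$.

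In general, an element $v \in P_i$ defines an $\F_p$-linear chain map $E \to P$ that sends the two generators to $v$ and $dv$. This induces a filtered map $\T(E^{\otimes p}) \to T$. By Lemma \ref{lemma-graded-pieces}(iii) we get $\delta_i\iota_i(F^*v)=c_i\,\iota_{i-1}(F^*dv)$. The elements $F^*v$ generate $F^*P_i$, so the lemma follows.
\end{proof}

We now extract $F^*P$ from $T$ by means of Deligne's d\'ecalage \cite{Deligne}.

\begin{proposition} \label{prop-decalage}
With notation as in Setup \ref{setup-cyclic}, let $U \sq T$ be the subcomplex given by
\[
U_n:=\{y \in \Fil_nT_n \ | \ \partial y \in \Fil_{n-1}T_{n-1}\},
\]
and let $\Fil_iU:=U \cap \Fil_iT$. Then:
\begin{enumerate}[\upshape (i)]
\item We have $\gr_iU=\tau_{\geq i}\gr_iT$.
\item There is an $R$-linear chain map $\rho \colon U \to F^*P$ which sends $\Fil_iU$ into degrees at most $i$, and which satisfies $\rho(w_0 \otimes v^{\otimes p})=F^*v$ for all $v \in P_0$.
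\end{enumerate}
\end{proposition}
\begin{proof}
If $n>i$ then $\Fil_iT_n \sq U_n$, so $\gr_iU_n=\gr_iT_n$. If $n<i$ then $U_n \sq \Fil_{i-1}T_n$, so $\gr_iU_n=0$. If $n=i$ then $\gr_iU_n=U_i/\Fil_{i-1}T_i$, which is the module of cycles of degree $i$ in $\gr_iT$. This proves (i).

An element $y \in U_n$ has a class $[y] \in H_n(\gr_nT)$, and $[\partial y]=\delta_n[y]$. Define $\lambda_n \in \F_p^\times$ by $\lambda_0=1$ and $\lambda_n=c_n\lambda_{n-1}$, and set $\rho(y):=\lambda_n\iota_n^{-1}[y]$. This is a chain map by Lemma \ref{lemma-connecting}. If $y \in \Fil_iU_n$ with $n>i$ then $[y]=0$. Finally, $w_0 \otimes v^{\otimes p}$ lies in $U_0$ and its class is $\iota_0(F^*v)$.
\end{proof}

\section{Frobenius and the Koszul complex} \label{scn-Koszul}

\subsection{Minimal complexes}

\begin{setup} \label{setup-Koszul}
We keep the notation of Setup \ref{setup-cyclic}. In addition, $K$ is the Koszul complex on a finite generating set of an ideal $J \sq R$, and we assume that
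\[
dP \sq JP \qquad \text{and} \qquad P_i=0 \text{ for } i>0.
\]
For $s \leq 0$ we write $h(s):=-\lfloor s/p \rfloor=\lceil -s/p \rceil$.
\end{setup}

The first step is to remove the linear part of the differential of the dg $K$-module $K \otimes P$.

\begin{lemma} \label{lemma-basis}
With notation as in Setup \ref{setup-Koszul}, the graded $K$-module $K \otimes P$ has a homogeneous basis $\{u'_a\}$ with $u'_a-u_a \in K_1 \otimes P_{|a|-1}$ and
\[
\partial u'_a=\sum_{|b| \leq |a|-2} t_{ab}\,u'_b, \qquad \text{where } t_{ab} \in \tau_{\geq \lceil m/2 \rceil}K \text{ for } m=|a|-|b|.
\]
\end{lemma}
\begin{proof}
Write $du_a=\sum_b r_{ab}u_b$ with $r_{ab} \in J$, and choose $\xi_{ab} \in K_1$ with $\partial\xi_{ab}=r_{ab}$. Set
\[
u'_a:=u_a-\sum_{|b|=|a|-1}\xi_{ab}\,u_b .
\]
This change of basis is unitriangular, so for each $i$ the elements $u'_b$ with $|b| \leq i$ form a $K$-basis of $K \otimes P_{\leq i}$. We have $\partial u'_a=\sum_b \xi_{ab}\,du_b$, which lies in $K \otimes P_{|a|-2}$. Hence $\partial u'_a$ has the stated form, with $t_{ab} \in K_{m-1}$ for degree reasons.

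If $m \geq 4$ then $m-1>\lceil m/2 \rceil$, and there is nothing more to prove. If $m$ is $2$ or $3$ then $m-1=\lceil m/2 \rceil$, and we must check that $t_{ab}$ is a cycle. The equation $\partial^2u'_a=0$ gives
\[
\partial t_{ab}=\sum_c \pm\, t_{ac}t_{cb},
\]
where the sum is over $c$ with $|b|+2 \leq |c| \leq |a|-2$. There is no such $c$ when $m \leq 3$.
\end{proof}

The basis $\{u'_a\}$ mixes $P$ with $K$, and Frobenius is not an endomorphism of the dg algebra $K$, so we cannot apply $F^*$ to it directly. Tensor powers, on the other hand, do make sense over $K$. In the next lemma we filter $K \otimes P^{\otimes p}$ by the subcomplexes $K \otimes P^{\otimes p}_{\leq s}$. We call this the fine filtration, to distinguish it from $\Fil$.

\begin{lemma} \label{lemma-quotient}
With notation as in Setup \ref{setup-Koszul}, there is a quotient $N$ of the complex of $R[C]$-modules $K \otimes P^{\otimes p}$ such that, for every $s \leq 0$, the map induced on the $s$-th graded piece of the fine filtration is the natural projection
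\[
K \otimes P^{\otimes p}_s \longrightarrow (K/\tau_{\geq h(s)}K) \otimes P^{\otimes p}_s .
\]
\end{lemma}
\begin{proof}
Since $K$ is graded-commutative, $C$ acts on the $p$-th tensor power of $K \otimes P$ over $K$, and this tensor power is equivariantly isomorphic to $K \otimes P^{\otimes p}$. For a tuple $\mathbf a=(a_1,\dots,a_p)$ put $|\mathbf a|:=|a_1|+\cdots+|a_p|$ and $u'_{\mathbf a}:=u'_{a_1} \otimes_K \cdots \otimes_K u'_{a_p}$. The elements $u'_{\mathbf a}$ with $|\mathbf a| \leq s$ form a $K$-basis of $K \otimes P^{\otimes p}_{\leq s}$, and $u'_{\mathbf a}$ is congruent to $u_{a_1} \otimes \cdots \otimes u_{a_p}$ modulo lower terms of the fine filtration. Let
\[
B:=\bigoplus_{\mathbf a} \big(\tau_{\geq h(|\mathbf a|)}K\big)\, u'_{\mathbf a} \ \sq \ K \otimes P^{\otimes p}.
\]
The group $C$ permutes the $u'_{\mathbf a}$ up to sign and preserves $|\mathbf a|$, so $B$ is an $R[C]$-submodule.

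We claim that $B$ is a subcomplex. By Lemma \ref{lemma-basis} and the Leibniz rule, $\partial u'_{\mathbf a}$ is a sum of terms $\pm\, t\,u'_{\mathbf b}$ with $|\mathbf b|=|\mathbf a|-m$ and $t \in \tau_{\geq \lceil m/2 \rceil}K$. Because $p \geq 2$, we have
\[
h(|\mathbf b|) \ \leq \ h(|\mathbf a|)+\lceil m/p \rceil \ \leq \ h(|\mathbf a|)+\lceil m/2 \rceil .
\]
The claim now follows from \eqref{eqn-multiplicative} and the fact that each $\tau_{\geq j}K$ is a subcomplex of $K$.

The $s$-th graded piece of $B$ is $(\tau_{\geq h(s)}K) \otimes P^{\otimes p}_s$. We may therefore take $N:=(K \otimes P^{\otimes p})/B$.
\end{proof}

\begin{proposition} \label{prop-cycle}
With notation as in Setup \ref{setup-Koszul}, let $v \in P_0$. Then $K \otimes F^*P$ has a cycle of degree $0$ whose component in $K_0 \otimes F^*P_0$ is $1 \otimes F^*v$.
\end{proposition}
\begin{proof}
Let $U$ and $\rho$ be as in Proposition \ref{prop-decalage}, and let $N$ be as in Lemma \ref{lemma-quotient}. Let $\Fil_iN$ be the image of $K \otimes \Fil_iP^{\otimes p}$, and filter $\T(N)$ accordingly. We have $\Fil_{-1}N=N$, because $P^{\otimes p}$ has no terms of positive degree and $h(0)=0$. Consider the filtered chain map
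\[
\theta \colon K \otimes U \longrightarrow K \otimes T \cong \T(K \otimes P^{\otimes p}) \longrightarrow \T(N).
\]
We claim that the restriction of $\theta$ to $K \otimes \Fil_{-1}U$ is injective on $H_{-1}$.

Fix $i \leq -1$. Since $h(pi)=-i$, there is a commutative diagram
\[
\begin{tikzcd}
K \otimes \tau_{\geq i}Y_i \arrow[r] \arrow[d] & (K/\tau_{\geq -i}K) \otimes Y_i \arrow[d] \\
K \otimes \gr_iU \arrow[r, "\gr_i\theta"] & \gr_i\T(N).
\end{tikzcd}
\]
The left arrow is a quasi-isomorphism by Lemma \ref{lemma-graded-pieces}(i) and Proposition \ref{prop-decalage}(i). The right arrow is the inclusion of the lowest step of the fine filtration on $\gr_i\T(N)$. The remaining graded pieces are the complexes $(K/\tau_{\geq -i}K) \otimes \T(P^{\otimes p}_s)$ with $pi<s<p(i+1)$, and these are contractible. So the right arrow is also a quasi-isomorphism.

We compute the top arrow using Lemma \ref{lemma-graded-pieces}(ii). The summand $Y_i'$ contributes no homology on either side. In total degree $q$ we therefore obtain the map
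\[
\bigoplus_{\substack{j+n=q \\ n \geq i}} H_j(K) \otimes (Y_i^\circ)_n \ \longrightarrow \ \bigoplus_{\substack{j+n=q \\ j<-i}} H_j(K) \otimes (Y_i^\circ)_n
\]
which is the identity on the summands common to both sides and is zero on the others. When $q=-1$, the inequality $n \geq i$ implies $j<-i$, so the map is injective. When $q=0$, the inequality $j<-i$ implies $n \geq i$, so the map is surjective. The claim follows from Lemma \ref{lemma-filtered}.

Now let $y:=1 \otimes w_0 \otimes v^{\otimes p} \in K_0 \otimes U_0$. Then $\partial y$ is a cycle of degree $-1$ in $K \otimes \Fil_{-1}U$, and its image $\theta(\partial y)=\partial\theta(y)$ is a boundary in $\T(N)$. By the claim, $\partial y=\partial y'$ for some $y' \in K \otimes \Fil_{-1}U$ of degree $0$. Thus $(1 \otimes \rho)(y-y')$ is a cycle of $K \otimes F^*P$. By Proposition \ref{prop-decalage}(ii) we have $(1 \otimes \rho)(y)=1 \otimes F^*v$, while $(1 \otimes \rho)(y')$ lies in $K \otimes (F^*P)_{\leq -1}$.
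\end{proof}

\subsection{Local rings}

\begin{theorem} \label{thm-local}
Let $(R,\fm,k)$ be a Noetherian local ring of characteristic $p>0$, and let $K$ be the Koszul complex on a finite generating set of $\fm$.
\begin{enumerate}[\upshape (i)]
\item The morphism $R \to F_*K$ given by $1 \mapsto 1$ factors in $D(R)$ through the projection $R \to k$.
\item For every complex $M$ of $R$-modules and every $e \geq 1$, there is an isomorphism in $D(R)$
\[
F^e_*(K \otimes M) \cong \bigoplus_j F^e_*H_j(K \otimes M)[j].
\]
In particular, if $H_j(K \otimes M) \neq 0$ then $k[j]$ is a direct summand of $F^e_*(K \otimes M)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $Q$ be the minimal free resolution of $k$, with $Q_0=R$, and let $\nu$ be the number of chosen generators of $\fm$. The complex $P:=(Q_{\leq \nu+1})^\vee$ satisfies the assumptions of Setup \ref{setup-Koszul} with $J=\fm$. Apply Proposition \ref{prop-cycle} to the element $1 \in P_0$. By \eqref{eqn-adjunction}, the resulting cycle is an $R$-linear chain map $\phi \colon Q_{\leq \nu+1} \to F_*K$ with $\phi(1)=1$. Since $K$ vanishes in degrees above $\nu$, extending $\phi$ by zero gives a chain map $\phi \colon Q \to F_*K$. This proves (i).

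For (ii) it suffices to treat $e=1$, as we may then apply the exact functor $F^{e-1}_*$. Let $L:=F_*(K \otimes M)$. The multiplication of $K$ induces an $R$-linear chain map $F_*K \otimes L \to L$, and the composition
\[
L=Q_0 \otimes L \longrightarrow Q \otimes L \xrightarrow{\ \phi \otimes 1\ } F_*K \otimes L \longrightarrow L
\]
is the identity. The complex $Q \otimes L$ represents $k \Lotimes_R L$. It is therefore isomorphic in $D(R)$ to a complex of $k$-vector spaces, and hence to such a complex $V$ with zero differential.

We have obtained morphisms $\alpha \colon L \to V$ and $\beta \colon V \to L$ in $D(R)$ with $\beta \circ \alpha=\mathrm{id}$. View $H(\alpha) \colon H(L) \to V$ as a map of complexes with zero differential. Then $\beta \circ H(\alpha) \colon H(L) \to L$ induces the identity on homology, so it is an isomorphism. The last assertion holds because each $F^e_*H_j(K \otimes M)$ is annihilated by $\fm$.
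\end{proof}

\section{Frobenius descent} \label{scn-descent}

For a ring of finite $F$-representation type \cite{SVdB}, the modules $F^e_*R$ have locally the same indecomposable summands once $e$ runs through a suitable arithmetic progression. This is the input for the Morita equivalences of \cite[Thm.~4.9]{QG}. We now show that if cones are allowed as well as summands, the corresponding statement holds for all $F$-finite rings and all $e \geq 1$.

\begin{theorem} \label{thm-generation}
Let $R$ be an $F$-finite ring, let $M \in D^b(R)$ be a complex with $M_\fp \neq 0$ for all $\fp \in \Spec(R)$, and let $e \geq 1$. Then $\thick(F^e_*M)=D^b(R)$.
\end{theorem}
\begin{proof}
Let $\cS:=\thick(F^e_*M)$, which is contained in $D^b(R)$ because $R$ is $F$-finite. Every finitely generated module has a prime filtration, so it is enough to show that $R/\fp \in \cS$ for all primes $\fp$. By Noetherian induction we may assume that $R/\fq \in \cS$ for all primes $\fq \supsetneq \fp$.

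Let $K$ be the Koszul complex on generators of $\fp$, and let $L:=F^e_*(K \otimes M)$. Since $K \otimes M \in \thick(M)$, we have $L \in \cS$. By Nakayama's lemma $(K \otimes M)_\fp$ has nonzero homology. Theorem \ref{thm-local} then shows that, after shifting $L$, the identity of the residue field of $R_\fp$ factors through $L_\fp$. Morphisms in $D^b(R)$ commute with localization, so by clearing denominators we find morphisms
\[
R/\fp \longrightarrow L \longrightarrow R/\fp
\]
whose composition is multiplication by some $f \notin \fp$.

Multiplication by $f$ on $R/\fp$ is thus zero in the Verdier quotient $D^b(R)/\cS$. It is also invertible there, because its cone $R/(\fp,f)$ lies in $\cS$ by the induction hypothesis. Hence $R/\fp$ is zero in the quotient, and as $\cS$ is thick this means that $R/\fp \in \cS$.
\end{proof}

\begin{corollary} \label{cor-schemes}
Let $X$ be a Noetherian $F$-finite scheme, let $E$ be a generator of the category of perfect complexes on $X$, and let $G \in D^b(\coh X)$ have support $X$. Then $F^e_*(E \Lotimes G)$ generates $D^b(\coh X)$ for every $e \geq 1$.
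\end{corollary}
\begin{proof}
We use the following local-to-global principle \cite[\S 1]{BILMP}. If $G' \in D^b(\coh X)$ and $\thick(G'_x)$ contains the residue field $k(x)$ for every $x \in X$, then $D^b(\coh X)$ is generated by the objects $A \Lotimes G'$ with $A$ perfect.

By Theorem \ref{thm-local} this applies to $G'=F^e_*G$. For a perfect complex $A$, the projection formula gives $A \Lotimes F^e_*G \cong F^e_*(\mathbf LF^{e*}A \Lotimes G)$. This lies in $\thick(F^e_*(E \Lotimes G))$ because $\mathbf LF^{e*}A \in \thick(E)$.
\end{proof}

When $X$ is separated these generators are strong, since $D^b(\coh X)$ has a strong generator by a theorem of Aoki \cite{Aoki}.

\begin{setup} \label{setup-descent}
Let $R$ be an $F$-finite ring. For every $e \geq 1$ fix a projective resolution $Q^e$ of $F^e_*R$. Let $\cE^e:=\Hom_R(Q^e,Q^e)$, a dg algebra whose homology in degree zero is the ring $\End_R(F^e_*R)$ of differential operators of level $e$. For $e,e' \geq 1$ let $\cH^{e,e'}:=\Hom_R(Q^e,Q^{e'})$, which is a dg $(\cE^{e'},\cE^e)$-bimodule.
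\end{setup}

The next result and its proof are the derived counterparts of \cite[Lemma 4.5, Thm.~4.9]{QG}.

\begin{theorem} \label{thm-descent}
With notation as in Setup \ref{setup-descent}, for all $e,e',e'' \geq 1$ composition induces a quasi-isomorphism of bimodules
\[
\cH^{e,e''} \Lotimes_{\cE^e} \cH^{e',e} \longrightarrow \cH^{e',e''}.
\]
Consequently $\cH^{e,e'} \Lotimes_{\cE^e}(-) \colon D(\cE^e) \to D(\cE^{e'})$ is an equivalence of categories, with inverse $\cH^{e',e} \Lotimes_{\cE^{e'}}(-)$.
\end{theorem}
\begin{proof}
For $Z \in D^b(R)$, composition gives a natural map
\[
\Hom_R(Q^e,Z) \Lotimes_{\cE^e} \cH^{e',e} \longrightarrow \Hom_R(Q^{e'},Z).
\]
Both sides are exact functors of $Z$, and the map is a quasi-isomorphism for $Z=Q^e$. It is therefore a quasi-isomorphism for all $Z \in \thick(F^e_*R)$, and by Theorem \ref{thm-generation} this includes $Z=Q^{e''}$. For the last statement, take $e''=e'$, and then interchange the roles of $e$ and $e'$.
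\end{proof}

\begin{remark}
Cones cannot be avoided, even when $R$ has finite $F$-representation type. If $R=\F_p[x]/(x^{p^a})$ and $e \leq a$, then $F^e_*R$ is a direct sum of copies of $R/(x^{p^{a-e}})$. The additive closure of $F^e_*R$ thus changes at every step until $e=a$.
\end{remark}

\section{Applications to homological dimension} \label{scn-applications}

In this section $(R,\fm,k)$ is a Noetherian local ring of characteristic $p>0$ and embedding dimension $\nu$. It need not be $F$-finite, and lengths are allowed to be infinite.

\begin{theorem} \label{thm-lengths}
Let $M$ and $N$ be finitely generated $R$-modules with $M \neq 0$. For all $e \geq 1$ and $t \geq 0$ we have
\begin{align*}
\dim_k\Tor^R_t(N,k) & \leq \sum_{j=0}^{\nu}\binom{\nu}{j}\length_R\Tor^R_{t-j}(N,F^e_*M), \\
\dim_k\Ext_R^t(k,N) & \leq \sum_{j=0}^{\nu}\binom{\nu}{j}\length_R\Ext_R^{t-j}(F^e_*M,N).
\end{align*}
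\end{theorem}
\begin{proof}
Let $K$ be the Koszul complex on $\nu$ generators of $\fm$, and let $L:=F^e_*(K \otimes M)$. Since $H_0(K \otimes M)=M/\fm M \neq 0$, Theorem \ref{thm-local} shows that $k$ is a direct summand of $L$ in $D(R)$. The left-hand sides are therefore bounded by the lengths of $\Tor^R_t(N,L)$ and $\Ext^t_R(L,N)$. The term of $L$ in degree $j$ is a direct sum of $\binom{\nu}{j}$ copies of $F^e_*M$, so filtering $L$ by degree bounds these lengths by the right-hand sides.
\end{proof}

\begin{corollary} \label{cor-pd}
Let $M$ and $N$ be finitely generated $R$-modules with $M \neq 0$, and let $e \geq 1$.
\begin{enumerate}[\upshape (i)]
\item If $\Tor^R_i(N,F^e_*M)=0$ for $\nu+1$ consecutive values of $i>0$, then $N$ has finite projective dimension.
\item If $\Ext_R^i(F^e_*M,N)=0$ for $\nu+1$ consecutive values of $i>0$, then $N$ has finite injective dimension.
\end{enumerate}
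\end{corollary}
\begin{proof}
We may assume that $N \neq 0$. Let $t$ be the largest of the given values of $i$. In case (i), Theorem \ref{thm-lengths} gives $\Tor^R_t(N,k)=0$, so the minimal free resolution of $N$ is finite. In case (ii) it gives $\Ext^t_R(k,N)=0$, where $t>\nu \geq \depth N$. The Bass numbers of $N$ are nonzero in all degrees between its depth and its injective dimension \cite[Thm.~1.1]{FFGR}, so the injective dimension is less than $t$.
\end{proof}

Together with the theorem of Peskine and Szpiro, part (i) shows that a finitely generated module $N$ has finite projective dimension if and only if $\Tor^R_i(N,F_*R)=0$ for all $i>0$. We end with a version for complexes that need not be resolutions.

\begin{corollary}
Let $P$ be a possibly unbounded complex of finite free $R$-modules with $dP \sq \fm P$. If $H_i(F^*P)=0$ for $t-\nu \leq i \leq t$, then $P_t=0$. In particular, $F^*P$ is acyclic only if $P=0$.
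\end{corollary}
\begin{proof}
Discarding the terms of $P$ outside degrees $t-\nu-1,\dots,t+1$ changes neither the hypothesis nor $P_t$, so we may assume that $P$ is bounded. Let $K$ be the Koszul complex on $\nu$ generators of $\fm$. As a complex of abelian groups $P \otimes F_*K$ is $F^*P \otimes K$, and the hypothesis implies that its homology in degree $t$ vanishes. By Theorem \ref{thm-local}, this homology has $H_t(P \otimes k)=P_t/\fm P_t$ as a direct summand. Hence $P_t=0$.
\end{proof}

\end{document}
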